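# The Calabi–Yau theorem and diameter estimates for pseudoeffective classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Calabi–Yau theorem to every pseudoeffective class on a compact Kähler manifold, including classes of volume zero. The solution defines a compact metric measure space which satisfies uniform diameter and non-collapsing estimates. For nef classes of full mass, in particular for semi-positive classes, it is the limit of collapsing Ricci-flat metrics, both as a current and in the measured Gromov–Hausdorff sense. No fibration is assumed.

*Keywords:* Monge–Ampère equation, pseudoeffective class, Dinh–Sibony–Sobolev space, collapsing, Gromov–Hausdorff topology.

*Mathematics Subject Classification:* 32U15, 32W20, 32Q25, 53C23.

## 1. Introduction

Throughout, $(X,\omega_X)$ is a connected compact Kähler manifold and $n=\dim X$. Given a Kähler class $\alpha$ and a smooth volume form $\mu$ of mass one, Yau's theorem [Y] provides a unique Kähler form $\omega\in\alpha$ with $\omega^n=(\int_X\alpha^n)\mu$. One would like to describe the limits of these metrics when $\alpha$ degenerates, above all when its volume tends to zero. In this paper we construct a candidate for the limit in every pseudoeffective class, and we prove convergence for a large family of nef classes.

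We begin with what is known. For $p>n$ and $K>0$, let $\mathcal P(p,K)$ be the set of absolutely continuous probability measures $\mu$ such that
$$\int_X|\psi|^p\,d\mu\le K\quad\text{for all $\omega_X$-psh $\psi$ with }\sup_X\psi=0 .$$
By Skoda's uniform integrability theorem, a bound on $\int_X f|\log f|^p\omega_X^n$ places $\mu=f\omega_X^n$ in such a set. Under this entropy bound and a lower bound on $f$, Guo–Phong–Song–Sturm [GPSS1] proved uniform diameter and non-collapsing estimates. Vu [Vu] removed the lower bound and allowed singular metrics in big semi-positive classes; see also [GT, GPSS2]. Big classes are treated in [NV], and optimal exponents in [ZZ]. These estimates give Gromov–Hausdorff precompactness, but they do not identify the limits.

In a big class, the Calabi–Yau equation was solved by Boucksom–Eyssidieux–Guedj–Zeriahi [BEGZ]. In a class of volume zero, it reads $0=0$. If $\alpha$ is the pull-back of a Kähler class by a fibration, there is a substitute equation on the base [ST, To1], whose solution describes the collapsed limit; see [Sz] for the metric statement. There is also a transverse Calabi–Yau theorem for smooth Kähler foliations [EK].

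A general class comes with neither structure. Tosatti [To2, Questions 3.2(a), (b) and 4.3] asks whether the Ricci-flat metrics in $\alpha+t\{\beta\}$ converge as currents when $t\to0$, whether the limit is independent of the Kähler form $\beta$, and what the Gromov–Hausdorff limit is. For classes containing only one positive current, and for the diameter on K3 surfaces, see [SSV, FO].

We use $d^c=i(\bar\partial-\partial)$. For a Kähler form $\omega$, the inequality $du\wedge d^cu\le\omega$ then means $|\nabla u|_\omega\le1$.

Let $\alpha$ be a pseudoeffective class, $\theta\in\alpha$ a smooth form, and $V$ the largest nonpositive $\theta$-psh function. We write $\theta_\psi:=\theta+dd^c\psi$. A $\theta$-psh function $\psi$ has *minimal singularities* if $\psi-V$ is bounded. With $\langle\cdot\rangle$ denoting the non-pluripolar product, put
$$m:=\max\{k\ge0:\langle\theta_V^k\rangle\ne0\},\qquad c(\beta):=\int_X\langle\theta_V^m\rangle\wedge\beta^{n-m}>0$$
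for a Kähler form $\beta$.

Let $\mathcal W_\alpha$ be the algebra of bounded functions $u\in W^{1,2}(X)$ such that $du\wedge d^cu\le aS$ for some constant $a$ and some closed positive current $S\in\alpha$. These functions belong to the Dinh–Sibony–Sobolev space [DS], so they are defined outside a pluripolar set. They replace the functions on the base of a fibration.

**Theorem 1.1.** *Let $\alpha$ be any pseudoeffective class, $\mu\in\mathcal P(p,K)$, and $\beta$ a Kähler form. There is exactly one closed positive current $T\in\alpha$ with minimal singularities such that*
$$\frac1{c(\beta)}\int_Xu\,\langle T^m\rangle\wedge\beta^{n-m}=\int_Xu\,d\mu\qquad\text{for all }u\in\mathcal W_\alpha. \tag{1.1}$$
*This current, denoted by $T_{\alpha,\mu}$, does not depend on $\beta$. If $\theta\le A\omega_X$ and $T_{\alpha,\mu}=\theta_\varphi$ with $\sup_X\varphi=0$, then $V-C\le\varphi\le V$, where $C$ depends only on $n,A,p,K$.*

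If $\alpha$ is big, then $m=n$ and $\mathcal W_\alpha\supset\mathcal C^\infty(X)$, so (1.1) is the equation of [BEGZ]. If $\alpha$ is pulled back from a Kähler class by a fibration, (1.1) is the equation on the base. Example 3.8 shows what happens in between. There is also a Kähler–Einstein version, which gives the canonical measure of Song–Tian [ST] when $K_X$ is semi-ample.

**Corollary 1.2.** *Suppose that $K_X$ is pseudoeffective. There is a unique probability measure $\mu$ with bounded density such that $T:=dd^c\log\mu$ is a positive current with minimal singularities and $T=T_{\{T\},\mu}$.*

Next we attach a metric space to the solution. For a closed positive current $T$, let
$$\mathcal L(T):=\{u\in W^{1,2}(X):du\wedge d^cu\le T\}.$$
We shall see that $\mathcal L(T_{\alpha,\mu})\subset L^\infty(\mu)$. Let $Z_{\alpha,\mu}$ be the Gelfand spectrum of the closed subalgebra of $L^\infty(\mu)$ generated by this set. It is a compact space, on which $\mu$ induces a probability measure $\nu$ of full support. As in [Ri], put
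$$d(z,z'):=\sup\{|u(z)-u(z')|:u\in\mathcal L(T_{\alpha,\mu})\}.$$

**Theorem 1.3.** *Let $\alpha=\{\theta\}$ be pseudoeffective with $\theta\le A\omega_X$, and let $\mu\in\mathcal P(p,K)$. Then $\mathcal L(T_{\alpha,\mu})\subset L^\infty(\mu)$, and $d$ is a distance inducing the topology of $Z_{\alpha,\mu}$. Moreover*
$$\operatorname{diam}(Z_{\alpha,\mu},d)\le C,\qquad \nu(B(z,r))\ge C^{-1}r^q\quad(z\in Z_{\alpha,\mu},\ 0<r\le1),$$
*where $C,q>0$ depend only on $n,A,p,K$. In particular, these spaces form a Gromov–Hausdorff precompact family.*

For a metric $\omega$ in the family of [Vu], the set $\mathcal L(\omega)$ consists of the $1$-Lipschitz functions on its smooth locus (see [DS, Proposition 3.1]). Hence $Z_{\alpha,\mu}$ is the metric completion of that locus, and [Vu, Theorem 1.1] is a special case of Theorem 1.3.

We turn to convergence. Let $\alpha$ be nef, and let $k$ be the largest integer with $\alpha^k\ne0$. We say that $\alpha$ has *full mass* if
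$$\int_X\langle\theta_V^k\rangle\wedge\omega_X^{n-k}=\alpha^k\cdot\{\omega_X\}^{n-k}.$$
This holds whenever $\alpha$ contains a positive current with bounded potentials, for instance when $\alpha$ is semi-positive. It also holds when $\alpha$ is nef and big [BEGZ].

**Theorem 1.4.** *Let $\alpha$ be a nef class which has full mass or satisfies $\alpha^2=0$. Let $\mu$ be a smooth volume form of mass one and $\beta$ a Kähler form. Let $\omega_t\in\alpha+t\{\beta\}$ be the Kähler form whose normalized volume form is $\mu$.*

*(i) As $t\to0$, $\omega_t$ converges weakly to $T_{\alpha,\mu}$.*

*(ii) If $\mathrm{Ric}(\omega_t)\ge-\Lambda\omega_t$ for a fixed $\Lambda\ge0$, then $(X,\omega_t,\mu)$ converges to $(Z_{\alpha,\mu},d,\nu)$ in the measured Gromov–Hausdorff sense.*

**Corollary 1.5.** *Let $X$ be a Calabi–Yau manifold and $\alpha$ a class containing a closed positive current with bounded potentials. The Ricci-flat metrics in $\alpha+t\{\beta\}$ converge as $t\to0$, weakly and in the measured Gromov–Hausdorff sense. The limits are $T_{\alpha,\mu}$ and $Z_{\alpha,\mu}$, where $\mu$ is the Calabi–Yau measure. They do not depend on $\beta$.*

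This answers Tosatti's questions for such classes. Some restriction on the way of approaching $\alpha$ is necessary, by an example of Filip–Tosatti [FT].

Theorems 1.1 and 1.3 hold for all pseudoeffective classes, and Theorem 1.4 covers all nef classes on surfaces. We do not know whether its hypothesis on $\alpha$ can be dropped in general. Proposition 3.7 shows that, for any nef class, only the weak convergence remains to be proved.

A few words about the proofs. We solve the Monge–Ampère equation in $\alpha+t\{\beta\}$ with the singularities of $V$ prescribed, using Darvas–Di Nezza–Lu [DDL2], and let $t\to0$. The measure on the left of (1.1) need not be the limit of the normalized Monge–Ampère measures. However, the energy of their difference, in the sense of [BBGZ], tends to zero. Proposition 2.2, an extension of the calculus of [Vu] to unbounded potentials, shows that functions in $\mathcal W_\alpha$ cannot detect such a difference.

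The uniform estimate combines Kołodziej's iteration [Ko] with auxiliary equations as in [GPT]. Uniqueness uses an induction of Błocki [Bl]. Independence of $\beta$ rests on the pointwise inequality behind the reverse Khovanskii–Teissier inequality [Po, LX], combined with a minimax argument. For the relation between currents and metric spaces in the non-collapsed case, see [GSS].

## 2. Dinh–Sibony functions and non-pluripolar products

Let $W^{1,2}_*(X)$ be the space of $u\in W^{1,2}(X)$ such that $du\wedge d^cu$ is dominated by a closed positive current. Such a function has a quasi-continuous representative, unique up to a pluripolar set, and we always use it.

In a chart, the convolutions $u_\epsilon$ converge to $u$ in capacity, and pointwise outside a pluripolar set [DMV, Theorem 2.10 and Corollary 2.11], [VV, Theorem 1.1]. If $du\wedge d^cu\le dd^cs$, then $du_\epsilon\wedge d^cu_\epsilon\le dd^cs_\epsilon$ by convexity.

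### 2.1. Masses

From now on, products of closed positive $(1,1)$-currents are non-pluripolar, and we omit the brackets. These products are closed, symmetric, multilinear and local in the plurifine topology, and they do not charge pluripolar sets [BT, BEGZ]. We need three further facts. Here $\sigma$ is a smooth closed real $(1,1)$-form and $\sigma_w=\sigma+dd^cw$.

**(F1)** [WN], [DDL1, Theorem 1.1]. The mass $\int_XT_1\wedge\dots\wedge T_n$ does not decrease when a factor is replaced by a less singular cohomologous current.

A $\sigma$-psh function $\phi\le0$ is a *model potential* if every $\sigma$-psh $w\le0$ with $w\le\phi+O(1)$ satisfies $w\le\phi$.

**(F2)** [DDL1, Remark 2.5 and Theorem 3.12]. Suppose $\int_X\sigma_\psi^n>0$. Let $P[\psi]$ be the regularized supremum of all $\sigma$-psh $w\le0$ with $w\le\psi+O(1)$. Then $P[\psi]$ is a model potential, and replacing $\psi$ by $P[\psi]$ does not change any mixed mass.

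**(F3)** [DDL2, Theorem 4.7 and Theorem A]. Let $\phi$ be a model potential of mass $W=\int_X\sigma_\phi^n>0$. For each non-pluripolar probability measure $\mu$, there is a unique $\sigma$-psh $w\le\phi$ with $\sup_Xw=0$ and $\sigma_w^n=W\mu$. For each smooth volume form $\Omega$, there is a $\sigma$-psh $w$ with $w-\phi$ bounded and $\sigma_w^n=We^w\Omega$.

Let $\mathcal M$ be the set of $\theta$-psh functions with minimal singularities. By (F1),
$$M_\beta(\psi):=c(\beta)^{-1}\theta_\psi^m\wedge\beta^{n-m}$$
is a probability measure for $\psi\in\mathcal M$.

Any closed positive $(1,1)$-current becomes cohomologous to a multiple of $\omega_X$ after adding a Kähler form. Thus (F1) and the definition of $m$ give
$$S_0\wedge\dots\wedge S_m\wedge T_1\wedge\dots\wedge T_{n-m-1}=0 \tag{2.1}$$
for all closed positive $S_i\in\alpha$ and all closed positive $T_i$, when $m<n$. We also have
$$\int_X(\theta_V+t\beta)^n=\binom nm c(\beta)\,t^{n-m}(1+o(1))\qquad(t\to0). \tag{2.2}$$

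### 2.2. Integration by parts

Let $\mathcal D$ be the space of bounded differences of quasi-psh functions.

**Lemma 2.1.** *The space $\mathcal D$ is an algebra. If $\psi,\psi'\in\mathcal M$, then $\psi-\psi'\in\mathcal W_\alpha$.*

*Proof.* Let $\psi,\psi'$ be $\sigma$-psh with $v=\psi-\psi'$ bounded. Replacing $\psi$ by a convex combination of $\psi,\psi'$ plus a constant, we may assume $0\le v\le1$. Put $g=\psi'+v^2/2$. For smooth potentials,
$$\sigma_g=v\sigma_\psi+(1-v)\sigma_{\psi'}+dv\wedge d^cv .$$
Apply this to convolutions of local potentials, whose difference still lies in $[0,1]$. In the limit, $g$ is $\sigma$-psh, $v\in W^{1,2}$, and $dv\wedge d^cv\le\sigma_g$. Both assertions follow. ∎

Let $R$ be a product of $n-1$ closed positive $(1,1)$-currents. For $h,v\in\mathcal D$, the measure $dd^cv\wedge R$ is defined by multilinearity. We put
$$dh\wedge d^cv\wedge R:=\tfrac12\big(dd^c(hv)-h\,dd^cv-v\,dd^ch\big)\wedge R .$$
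These agree with the Bedford–Taylor products on plurifine open sets where all potentials are bounded. Hence positivity, the Leibniz rule and the Cauchy–Schwarz inequality hold.

The integration by parts formula of Xia [X] and Lu [Lu, Theorem 1.2] states that $\int h\,dd^cv\wedge R=\int v\,dd^ch\wedge R$. It is stated for big classes and extends to all classes by writing $T_i=(T_i+\omega_X)-\omega_X$. Therefore
$$E_R(h,v):=-\int_Xh\,dd^cv\wedge R=\int_Xdh\wedge d^cv\wedge R$$
is a positive semi-definite symmetric form on $\mathcal D$. We write $E_R(v)=E_R(v,v)$.

### 2.3. Energy estimates

**Proposition 2.2.** *Let $u\in W^{1,2}(X)$ satisfy $du\wedge d^cu\le S$, with $S$ closed and positive. Let $\chi\in\mathcal C^\infty(\mathbb R)$ have compactly supported derivative. Then for $v\in\mathcal D$ and $R$ as above,*
$$\Big|\int_X\chi(u)\,dd^cv\wedge R\Big|^2\le E_R(v)\int_X\chi'(u)^2\,S\wedge R .$$

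*Proof.* After truncation we may assume that $u$ is bounded. Let $\Phi\le0$ be the sum of nonpositive global potentials of $S$ and of the factors of $R$. It is $B\omega_X$-psh for some $B$. The function $\kappa=\max\{1+\Phi/k,0\}$ is $(B/k)\omega_X$-psh with values in $[0,1]$, so
$$E_R(\kappa)\le \frac Bk\int_X\omega_X\wedge R. \tag{2.3}$$

Take a partition of unity $(\rho_i)$ subordinate to charts in which $S=dd^cs_i$. Let $u_{i,\epsilon}$ and $s_{i,\epsilon}$ be the convolutions in these charts. Put $u_\epsilon=\sum\rho_iu_{i,\epsilon}$ and $h=\kappa\chi(u_\epsilon)\in\mathcal D$. In the decomposition
$$du_\epsilon=\sum_i\rho_i\,du_{i,\epsilon}+\sum_iu_{i,\epsilon}\,d\rho_i,$$
the last sum is bounded and tends to zero outside a pluripolar set. By convexity and the triangle inequality,
$$E_R(h)^{1/2}\le\|\chi\|_\infty E_R(\kappa)^{1/2}+\Big(\sum_i\int\rho_i\kappa^2\chi'(u_\epsilon)^2\,dd^cs_{i,\epsilon}\wedge R\Big)^{1/2}+o(1)$$
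as $\epsilon\to0$.

On the plurifine open set $\{\kappa>0\}$, all local potentials involved, including $s_{i,\epsilon}\ge s_i$, exceed a constant $-k'$. By locality we may replace each of them by its maximum with $-k'$. They are then uniformly bounded and converge in capacity. The weights are uniformly bounded, quasi-continuous, and converge in capacity. By [GZ, Theorem 4.26], the sum in parentheses tends to $\int\kappa^2\chi'(u)^2S\wedge R$.

Now use $|E_R(h,v)|^2\le E_R(h)E_R(v)$, let $\epsilon\to0$, and then let $k\to\infty$. The conclusion follows from (2.3) and dominated convergence. ∎

**Lemma 2.3.** *Let $\varphi,\varphi'\in\mathcal M$ and $v=\varphi'-\varphi$. Then $\int v\,M_\beta(\varphi')\le\int v\,M_\beta(\varphi)$. If equality holds, then $\int v\,M_\beta(\psi)$ is independent of $\psi\in\mathcal M$.*

*Proof.* We may assume $m\ge1$. We have
$$c(\beta)\int_X v\,\big(M_\beta(\varphi)-M_\beta(\varphi')\big)=\sum_{j=0}^{m-1}E_{\theta_{\varphi'}^j\wedge\theta_\varphi^{m-1-j}\wedge\beta^{n-m}}(v)\ge0 .$$
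Suppose that this vanishes. Fix $\psi\in\mathcal M$ and put $g=\psi-\varphi$. We claim that $E_R(v)=0$ whenever $R$ is the product of $\beta^{n-m}$ with $m-1$ factors taken from $\theta_\varphi,\theta_{\varphi'},\theta_\psi$.

We argue by induction on the number of factors $\theta_\psi$. If $R=\theta_\psi\wedge\Theta$, then
$$E_{\theta_\psi\wedge\Theta}(v)-E_{\theta_\varphi\wedge\Theta}(v)=-\int_Xv\,dd^cv\wedge dd^cg\wedge\Theta=E_{\theta_{\varphi'}\wedge\Theta}(v,g)-E_{\theta_\varphi\wedge\Theta}(v,g).$$
The right side vanishes by the induction hypothesis and the Cauchy–Schwarz inequality, which proves the claim.

Finally, $c(\beta)\int v\,(M_\beta(\varphi)-M_\beta(\psi))$ is a sum of terms $E_R(v,g)$ with such $R$, so it is zero. ∎

## 3. Proofs of the main results

We start with Theorem 1.1. The constant in the next lemma does not depend on the mass $W$.

**Lemma 3.1.** *In (F3), suppose that $\sigma\le(A+1)\omega_X$ and $\mu\in\mathcal P(p,K)$. Then $w\ge\phi-C$, with $C$ depending only on $n,A,p,K$.*

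*Proof.* If $g\le\phi$ is $\sigma$-psh, the mass of $\max\{w,g-\delta\}$ is at most $W$ by (F1). Using locality and letting $\delta\to0$, we obtain the comparison principle
$$\int_{\{w<g\}}\sigma_g^n\le W\mu(\{w<g\}). \tag{3.1}$$

Put $a(s)=\mu(\{w<\phi-s\})$ and $B=K(A+1)^p$. Then $a(s)\le Bs^{-p}$. Suppose that $0<a(s)<1/2$. Let $\psi$ be the solution given by (F3) for the measure $a(s)^{-1}\mathbf 1_{\{w<\phi-s\}}\mu$, and set
$$\epsilon=(2a(s))^{1/n},\qquad g=(1-\epsilon)\phi+\epsilon\psi-s .$$
On $\{w<g\}\subset\{w<\phi-s\}$ we have $\sigma_g^n\ge2W\mu$. Thus (3.1) gives $w\ge g$ $\mu$-almost everywhere. Hence, for $r>0$,
$$a(s+r)\le\mu(\{\psi<-r/\epsilon\})\le Br^{-p}(2a(s))^{p/n}.$$
As $p>n$, De Giorgi's iteration yields $a(C)=0$ for a constant $C$ as stated.

Now let $\psi$ be the solution for a smooth positive volume form, and take $g=(1-\epsilon)\phi+\epsilon\psi-C$ with $0<\epsilon<1$. By (3.1), $\{w<g\}$ has Lebesgue measure zero. Letting $\epsilon\to0$ gives $w\ge\phi-C$ almost everywhere, hence everywhere. ∎

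**Proposition 3.2.** *Let $t_j\downarrow0$ and $\theta_j=\theta+t_j\beta$. Let $\phi_j\ge V$ be model $\theta_j$-psh functions whose masses satisfy*
$$W_j=\binom nm c(\beta)\,t_j^{n-m}(1+o(1)). \tag{3.2}$$
*Let $\mu_j\in\mathcal P(p,K)$ converge to $\mu$ in total variation, and let $\varphi_j$ be the solutions given by (F3). If $\varphi_j\to\varphi$ in $L^1$, then $V-C\le\varphi\le V$, with $C$ as in Lemma 3.1, and $\theta_\varphi$ solves (1.1).*

*Proof.* For large $j$ we have $\phi_j-C\le\varphi_j\le\phi_j$. The limit $\varphi$ is $\theta$-psh and nonpositive, so $V-C\le\varphi\le V$. Put
$$\hat\varphi_j=\max\{\varphi,\phi_j-C-1\},\qquad v_j=\varphi_j-\hat\varphi_j,\qquad\hat\mu_j=W_j^{-1}(\theta_j+dd^c\hat\varphi_j)^n .$$
Then $|v_j|\le C+1$, and $\hat\mu_j$ is a probability measure.

Let $V_j\ge\phi_j$ be the largest nonpositive $\theta_j$-psh function. Since $V_j\downarrow V$, the plurifine open sets $O_j=\{V>V_j-1\}$ increase to $\{V>-\infty\}$. On $O_j$ we have $\hat\varphi_j=\varphi$. By locality and (3.2),
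$$\hat\mu_j\ge(1-o(1))\mathbf 1_{O_j}M_\beta(\varphi).$$
Both measures have mass one, so $\hat\mu_j\to M_\beta(\varphi)$ in total variation.

For $0\le k\le n-1$, let
$$R_{j,k}=W_j^{-1}(\theta_j+dd^c\varphi_j)^k\wedge(\theta_j+dd^c\hat\varphi_j)^{n-1-k}.$$
Then $\mu_j-\hat\mu_j=\sum_kdd^cv_j\wedge R_{j,k}$, and therefore
$$0\le\sum_kE_{R_{j,k}}(v_j)=\int_Xv_j\,M_\beta(\varphi)-\int_Xv_j\,d\mu+o(1).$$
The second integral tends to zero, because $v_j\to0$ in Lebesgue measure and $\mu$ is absolutely continuous. By Hartogs' lemma, $\limsup v_j\le0$ outside a pluripolar set. By Fatou's lemma, the first integral has nonpositive upper limit. Thus $E_{R_{j,k}}(v_j)\to0$ for each $k$.

Let $u\in\mathcal W_\alpha$, with $du\wedge d^cu\le aS$ and $S\in\alpha$. The potential of $S$ is at most $V+O(1)\le\phi_j+O(1)$, so (F1) gives
$$\int_XS\wedge R_{j,k}\le\int_X(S+t_j\beta)\wedge R_{j,k}\le1 .$$
By Proposition 2.2, $\int u\,d(\mu_j-\hat\mu_j)\to0$. This is (1.1). ∎

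To compare two Kähler forms, we need two standard facts about the absolutely continuous part $\eta_{ac}$ of a current.

**Lemma 3.3.** *Let $\eta$ be a closed positive $(1,1)$-current and $\beta'$ a Kähler form. Then $\eta_{ac}^m\wedge\beta'^{\,n-m}\le\eta^m\wedge\beta'^{\,n-m}$. If $\eta^n\ge\tau$ for a continuous nonnegative $(n,n)$-form $\tau$, then $\eta_{ac}^n\ge\tau$ almost everywhere.*

*Proof.* For the first assertion, locality reduces us to bounded potentials. We then regularize by convolution and use Fatou's lemma.

For the second, the mixed Monge–Ampère inequality [BEGZ, Proposition 1.11] gives $\eta\wedge\gamma^{n-1}\ge\tau^{1/n}(\gamma^n)^{1-1/n}$ for every constant positive form $\gamma$ in a chart. Take absolutely continuous parts and minimize over a countable dense set of $\gamma$. ∎

**Proposition 3.4.** *Let $\beta,\beta'$ be Kähler forms, let $\psi\in\mathcal M$, and let $v$ be a difference of two elements of $\mathcal M$. Then $\int v\,M_\beta(\psi)=\int v\,M_{\beta'}(\psi)$.*

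*Proof.* We may assume that $v\ge0$ and $r:=n-m\ge1$. Put $T=\theta_\psi$. Fix $t>0$ and let $\sigma=\theta+t\beta$. Let $\phi=P[V]$ be the envelope with respect to $\sigma$; its mass is $W=\int(\theta_V+t\beta)^n$.

Let $\mathcal K$ be the set of positive currents $\sigma_w$ with $w\le\phi+O(1)$. It is convex, and it is compact because $\phi$ is a model potential. Define $\lambda>0$ by
$$\lambda^{r}=W\Big/\Big(\binom nm\int_X(\theta_V+t\beta)^m\wedge\beta'^{\,r}\Big).$$

*Step 1. For every $\eta\in\mathcal K$,*
$$\int_Xv\,T^m\wedge\eta^r\le t^r\int_Xv\,T^m\wedge\beta^r. \tag{3.3}$$

Put $N_v(w)=\int v\,T^m\wedge\sigma_w^r$. If $w-w'$ is bounded, integration by parts expresses $N_v(w)-N_v(w')$ as a sum of integrals of $w-w'$ against products containing $dd^cv\wedge T^m$. These vanish by (2.1).

If $w\le w'+O(1)$, apply this to $\max\{w,w'-k\}$ and let $k\to\infty$. Locality gives $N_v(w)\le N_v(w')$.

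In particular $N_v(V)\le N_v(\phi)$, and the same holds with $\|v\|_\infty-v$ in place of $v$. The sum of these two inequalities is an equality by (F2), so $N_v(\phi)=N_v(V)$. By (2.1), $N_v(V)$ is the right side of (3.3).

*Step 2. We find $\eta\in\mathcal K$ with a lower bound on every $r$-plane.*

For a semi-positive $(1,1)$-form $\gamma$ at a point, let
$$G(\gamma)=\min_\Pi\big(\det\gamma|_\Pi\big/\det\beta'|_\Pi\big)^{1/r},$$
where $\Pi$ runs over the complex $r$-planes. The function $G$ is concave and homogeneous of degree one. Since $G(\gamma)^r$ is the product of the $r$ smallest eigenvalues of $\gamma$ relative to $\beta'$,
$$\gamma^n\le\binom nm G(\gamma)^r\,\gamma^m\wedge\beta'^{\,r}. \tag{3.4}$$

Consider pairs $(\Gamma,\tau)$ of continuous nonnegative forms, of bidegrees $(n-1,n-1)$ and $(n,n)$, such that $\gamma\wedge\Gamma\ge G(\gamma)\tau$ pointwise for all $\gamma\ge0$. They form a convex cone.

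Given such a pair with $\int\tau=1$, (F3) provides $\eta\in\mathcal K$ with $\eta^n=W\tau$. By (3.4), Lemma 3.3, (F1) and (F2),
$$\int_XG(\eta_{ac})^{-r}\tau\le\binom nm W^{-1}\int_X\eta^m\wedge\beta'^{\,r}\le\lambda^{-r}.$$
Jensen's inequality gives $\int\eta\wedge\Gamma\ge\int G(\eta_{ac})\tau\ge\lambda$. Here $\int\eta\wedge\Gamma$ is the ordinary pairing of a current with a form.

The function $\int\eta\wedge\Gamma-\lambda\int\tau$ is continuous and affine in $\eta$, and linear in the pair. By the minimax theorem, a single $\eta\in\mathcal K$ satisfies
$$\int_X\eta\wedge\Gamma\ge\lambda\int_X\tau\qquad\text{for all pairs }(\Gamma,\tau). \tag{3.5}$$

*Step 3. This current satisfies*
$$T^m\wedge\eta^r\ge\lambda^r\,T^m\wedge\beta'^{\,r}. \tag{3.6}$$

Fix $\delta>0$. On a small coordinate ball, write $\eta=dd^cw$ and choose a constant form $\beta_0$ with $\beta_0\le\beta'\le(1+\delta)\beta_0$. Define $G_0$ using $\beta_0$, so that $G\le G_0\le(1+\delta)G$. The function $G_0$ is the infimum of the positive definite linear forms $\ell\ge G_0$. By (3.5), $\ell(dd^cw)\ge\lambda$ in the sense of distributions for each such $\ell$.

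For $B$ large, the function $B|z|^2$ satisfies all these linear inequalities too. Hence so do $\max\{w,B|z|^2-k\}$ and its convolutions $w_{k,\epsilon}$. It follows that $G(dd^cw_{k,\epsilon})\ge\lambda/(1+\delta)$.

For semi-positive forms $\gamma,\gamma'$ we have $\gamma'^{\,m}\wedge\gamma^r\ge G(\gamma)^r\gamma'^{\,m}\wedge\beta'^{\,r}$, as one sees by diagonalizing $\gamma'$. Apply this with $\gamma=dd^cw_{k,\epsilon}$, and with $\gamma'$ obtained by truncating and regularizing a local potential of $T$. Bedford–Taylor convergence and locality give (3.6) with $\lambda/(1+\delta)$ in place of $\lambda$. Then let $\delta\to0$.

By (3.3) and (3.6),
$$\lambda^r\int_Xv\,T^m\wedge\beta'^{\,r}\le t^r\int_Xv\,T^m\wedge\beta^r .$$
By (2.2), $\lambda^r/t^r\to c(\beta)/c(\beta')$ as $t\to0$. Thus $\int v\,M_{\beta'}(\psi)\le\int v\,M_\beta(\psi)$. Exchanging $\beta$ and $\beta'$ gives equality. ∎

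*End of the proof of Theorem 1.1.* Let $\phi_j=P[V]$ be the envelope with respect to $\theta+t_j\beta$. By (F2) and (2.2), condition (3.2) holds. A subsequence of the solutions $\varphi_j$ for $\mu_j=\mu$ converges in $L^1$. Proposition 3.2 then gives a solution of (1.1) with the stated bound.

Let $\varphi,\varphi'\in\mathcal M$ be solutions for Kähler forms $\beta,\beta'$, possibly equal, and put $v=\varphi'-\varphi$. By Lemma 2.1 and Proposition 3.4,
$$\int_Xv\,M_\beta(\varphi')=\int_Xv\,M_{\beta'}(\varphi')=\int_Xv\,d\mu=\int_Xv\,M_\beta(\varphi).$$
By Lemma 2.3, $\int v\,M_\beta(\psi)$ does not depend on $\psi\in\mathcal M$. Take for $\psi$ a solution associated with an arbitrary smooth probability measure $\mu'$. Then $\int v\,d\mu'$ does not depend on $\mu'$, so $v$ is constant. ∎

*Proof of Corollary 1.2.* Fix a smooth volume form $\Omega$ and put $\theta=dd^c\log\Omega$. With $\phi_j$ as in the last proof, solve $(\theta_j+dd^cw_j)^n=W_je^{w_j}\Omega$ by (F3). Since $\int e^{w_j}\Omega=1$, the numbers $\sup_Xw_j$ are bounded. Along a subsequence, $w_j\to\varphi$ in $L^1$, and the uniformly bounded densities $e^{w_j}$ converge to $e^\varphi$ in $L^1$. By Proposition 3.2, $\mu=e^\varphi\Omega$ has the required properties.

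If $e^{\varphi'}\Omega$ is another solution, then (1.1) and Lemma 2.3 give $\int(\varphi'-\varphi)(e^{\varphi'}-e^\varphi)\Omega\le0$. Hence $\varphi'=\varphi$. ∎

We come to Theorem 1.3. Write $T=T_{\alpha,\mu}=\theta_\varphi$ with $\sup_X\varphi=0$. Below, positive constants $c,C$ depend only on $n,A,p,K$. The set $\mathcal L(T)$ is convex and symmetric, and it is stable under maxima and addition of constants.

**Lemma 3.5.** *There is $q=q(n,p)$ such that for $u\in\mathcal L(T)$, $s\in\mathbb R$ and $0<r\le1$,*
$$\mu(\{u>s+r\})>0\ \Longrightarrow\ \mu(\{u>s\})\ge c\,r^q. \tag{3.7}$$
*Moreover $\|u-\int u\,d\mu\|_{L^\infty(\mu)}\le C$.*

*Proof.* If $m=0$, the left side of (1.1) is independent of $\mu$, so $\mathcal W_\alpha$ consists of constants and there is nothing to prove. Assume $m\ge1$, and put $p'=(n+p)/2$.

Suppose that $\mu'\in\mathcal P(p',C)$, and let $\theta_\psi=T_{\alpha,\mu'}$ with $\sup_X\psi=0$. By Theorem 1.1, $v=\psi-\varphi$ satisfies $|v|\le C$. Put
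$$\mu_j=c(\beta)^{-1}\theta_\psi^j\wedge T^{m-j}\wedge\beta^{n-m},\qquad R_j=c(\beta)^{-1}\theta_\psi^j\wedge T^{m-1-j}\wedge\beta^{n-m}.$$
Then $\mu_{j+1}-\mu_j=dd^cv\wedge R_j$ and $T\wedge R_j=\mu_j$. By (1.1),
$$\sum_jE_{R_j}(v)=\int_Xv\,d(\mu-\mu')\le C\|\mu-\mu'\|,$$
where $\|\cdot\|$ is the total variation. Proposition 2.2 yields
$$\Big|\int_X\chi(u)\,d(\mu_{j+1}-\mu_j)\Big|^2\le C\|\mu-\mu'\|\int_X\chi'(u)^2d\mu_j. \tag{3.8}$$
Since $\chi(u)\in\mathcal W_\alpha$, the function $u$ has the same distribution under $\mu_0$ as under $\mu$, and under $\mu_m$ as under $\mu'$.

Let $F=\{u>s+r\}$ and $a=\mu(F)>0$. Choose
$$\gamma=1-p'/p,\qquad b=a^{1-\gamma},\qquad\mu'=(1-b)\mu+ba^{-1}\mathbf 1_F\,\mu .$$
By Hölder's inequality, $\mu'\in\mathcal P(p',2K^{p'/p})$. Also $\|\mu-\mu'\|\le2b$.

Put $x_j=\mu_j(\{u>s+jr/m\})$, so that $x_0=\mu(\{u>s\})$ and $x_m\ge b$. Apply (3.8) to a function $\chi$ increasing from $0$ to $1$ on $[s+jr/m,\,s+(j+1)r/m]$, with $\chi'\le2m/r$. We get
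$$x_{j+1}\le x_j+Cr^{-1}(bx_j)^{1/2}.$$
Thus $y_j=\min\{x_j/b,1\}$ satisfies $y_{j+1}\le Cr^{-1}y_j^{1/2}$ and $y_m=1$. With $N=2^{n+1}$, this gives
$$\mu(\{u>s\})\ge c\,r^N\mu(\{u>s+r\})^{1-\gamma}.$$
Iterate this inequality along the levels $s+r(1-2^{-k})$. The corresponding superlevel sets have measure at least $a$, and $a^{(1-\gamma)^k}\to1$. We obtain (3.7) with $q=N/\gamma$.

Applying (3.7) to $\pm u$ shows that $u\in L^\infty(\mu)$. Let $s_0$ be its essential supremum. By (3.7), $\mu(\{u>s_0-2\})\ge c$, so the normalized restriction $\mu'$ of $\mu$ to this set lies in $\mathcal P(p',C)$. Use (3.8) with $|\chi'|\le1$ and with $\chi$ equal to the identity on the essential range of $u$. Summing over $j$ gives
$$s_0-2-\int_Xu\,d\mu\le\int_Xu\,d(\mu'-\mu)\le C .$$
The same argument applies to $-u$. ∎

*Proof of Theorem 1.3.* Lemma 3.5 gives $\mathcal L(T)\subset L^\infty(\mu)$ and the diameter bound.

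Let $\mathcal L_0$ consist of the $u\in\mathcal L(T)$ with $\int u\,\omega_X^n=0$. It is compact in $L^2$, by the Poincaré inequality, Rellich's theorem and weak lower semicontinuity. If $u_k\to u$ in $\mathcal L_0$, then $\pm(u_k-u)/2\in\mathcal L(T)$ tends to zero in $\mu$-measure. By (3.7), it tends to zero in $L^\infty(\mu)$.

Hence the image of $\mathcal L_0$ in $\mathcal C(Z_{\alpha,\mu})$ is compact, and $d$ is continuous. Since $d$ separates points, it induces the topology.

The function $d(z,\cdot)$ is a uniform limit of finite maxima of functions $|u-u(z)|$ with $u\in\mathcal L_0$. So it comes from an element of $\mathcal L(T)$. Since $\nu$ has full support, (3.7) applied to $-d(z,\cdot)$ gives $\nu(B(z,r))\ge c(r/2)^q$. ∎

For the next two statements, $\alpha$ is an arbitrary nef class and $\mu$ is a smooth volume form. Let $t_j\to0$, and let $\omega_j\in\alpha+t_j\{\beta\}$ be Kähler forms with normalized volume form $\mu$. We assume that
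$$\mathrm{Ric}(\omega_j)\ge-\Lambda\omega_j,\qquad\omega_j\to T\ \text{ weakly}.$$
The diameters of $(X,\omega_j)$ are bounded, by Theorem 1.3.

**Lemma 3.6.** *Every $u\in\mathcal L(T)$ is the $L^2(\mu)$-limit of functions $u_j\in\mathcal L(\omega_j)$.*

*Proof.* Norms and gradients refer to $\omega_j$, and integrals to $\mu$. Write $\omega_j+dd^cw_j=T+t_j\beta$ with $w_j\to0$ in $L^1$. This current dominates $du\wedge d^cu$, so $\|\nabla u\|_2^2\le n$.

Choose positive $\delta_j\to0$ such that $G_j=\{w_j>-\delta_j\}$ satisfies $\mu(G_j)\to1$. The function $h_j=\max\{w_j+\delta_j,0\}$ is bounded and $\omega_j$-psh. By locality, and because $\Delta h_j\ge-n$,
$$\omega_j+dd^ch_j\ge\mathbf 1_{G_j}\,du\wedge d^cu,\qquad\|\nabla h_j\|_2^2\le n\int h_j\longrightarrow0. \tag{3.9}$$

Fix $\tau>0$. Let $P_\tau$ be the heat semigroup of $\omega_j$, and $\vec P_\tau$ the Hodge heat semigroup on $1$-forms, identified with vector fields. Let $\xi_0$ be smooth with $\|\xi_0\|_1\le1$, and put $\xi=\vec P_\tau\xi_0$. We use the domination $|\vec P_\tau\xi_0|\le e^{\Lambda\tau}P_\tau|\xi_0|$ [HSU], the heat kernel upper bound [LY], and Bochner's formula. They give
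$$\|\xi\|_1\le e^{\Lambda\tau},\qquad\|\xi\|_\infty+\|\nabla\xi\|_2\le C_\tau,$$
with $C_\tau$ independent of $j$ and $\xi_0$.

We have $\int\langle\nabla P_\tau u,\xi_0\rangle=\int\langle\nabla u,\xi\rangle$. The contribution of $X\setminus G_j$ to the last integral is at most $C_\tau(n\mu(X\setminus G_j))^{1/2}$, which tends to zero. With $\rho=(|\xi|^2+\epsilon^2)^{1/2}$, the Cauchy–Schwarz inequality and (3.9) give
$$\Big(\int_{G_j}\langle\nabla u,\xi\rangle\Big)^2\le\int\rho\ \cdot\int\frac{|\xi|^2+\nabla^2h_j(\xi,\xi)+\nabla^2h_j(J\xi,J\xi)}{\rho},$$
where the Hessian is taken in the sense of distributions.

Since $|\nabla(\xi\otimes\xi/\rho)|\le3|\nabla\xi|$, one integration by parts bounds the Hessian terms by $C_n\|\nabla h_j\|_2\|\nabla\xi\|_2$. This tends to zero. Letting $\epsilon\to0$ and taking the supremum over $\xi_0$, we find
$$\limsup_{j\to\infty}\|\nabla P_\tau u\|_\infty\le e^{\Lambda\tau}.$$
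Also $\|P_\tau u-u\|_2^2\le\tau\|\nabla u\|_2^2\le n\tau$. It remains to let $\tau_j\to0$ slowly and to put $u_j=P_{\tau_j}u/\max\{1,\|\nabla P_{\tau_j}u\|_\infty\}$. ∎

**Proposition 3.7.** *The spaces $(X,\omega_j,\mu)$ converge in the measured Gromov–Hausdorff sense to a limit which depends only on $T$ and $\mu$. If $T=T_{\alpha,\mu}$, the limit is $(Z_{\alpha,\mu},d,\nu)$.*

*Proof.* Let $(u^k)_{k\in\mathbb N}$ be $L^2$-dense in $\mathcal L(T)$. Let $\pi$ be the image of $\mu$ under $(u^k):X\to\mathbb R^{\mathbb N}$, where $\mathbb R^{\mathbb N}$ has the product topology.

By Theorem 1.3, the sequence of spaces is precompact, and any subsequential limit $(Y,d_Y,\nu_Y)$ has a measure of full support. Choose $u_j^k\to u^k$ as in Lemma 3.6. By the Arzelà–Ascoli theorem, we may assume that $u_j^k$ converges to a $1$-Lipschitz function $\bar u^k$ on $Y$. The map $(\bar u^k)$ sends $\nu_Y$ to $\pi$, so its image is $\operatorname{Supp}\pi$.

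Fix $y\in Y$. The function $g=d_Y(y,\cdot)$ is a limit of distance functions $g_j\in\mathcal L(\omega_j)$. These are bounded in $W^{1,2}(X,\omega_X)$, so a subsequence converges in $L^2$ to some $u\in\mathcal L(T)$. For each $k$,
$$\|g-\bar u^k\|_{L^2(\nu_Y)}=\lim_j\|g_j-u_j^k\|_{L^2(\mu)}=\|u-u^k\|_{L^2(\mu)} .$$
Thus $g$ is an $L^2$-limit of functions $\bar u^k$. As they are $1$-Lipschitz, it is also a uniform limit. Consequently
$$d_Y(y,y')=\sup_k|\bar u^k(y)-\bar u^k(y')| .$$
So $(Y,d_Y,\nu_Y)$ is isomorphic to $\operatorname{Supp}\pi$, equipped with the supremum distance and the measure $\pi$. This does not depend on the subsequence.

If $T=T_{\alpha,\mu}$, the proof of Theorem 1.3 shows that $(u^k)$ is uniformly dense in $\mathcal L(T)$. Hence $(u^k)$ identifies $(Z_{\alpha,\mu},d,\nu)$ with the same space. ∎

*Proof of Theorem 1.4.* By Proposition 3.7, it suffices to prove (i).

Suppose first that $\alpha$ has full mass. For Kähler forms $\beta_i$ and any $l$, (F1) applied to the Kähler classes $\alpha+t\{\omega_X\}$ gives, as $t\to0$,
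$$\alpha^l\cdot\{\beta_1\}\cdots\{\beta_{n-l}\}-\int_X\theta_V^l\wedge\beta_1\wedge\dots\wedge\beta_{n-l}\ge0 .$$
Hence $m=k$. For $l=m$, this multilinear expression vanishes when all $\beta_i=\omega_X$. Writing a large multiple of $\omega_X$ as $\beta$ plus a Kähler form, we see that it also vanishes when all $\beta_i=\beta$.

Therefore $(\alpha+t_j\{\beta\})^n$ satisfies (3.2). Apply Proposition 3.2, taking for $\phi_j$ the largest nonpositive $\theta_j$-psh function. It shows that every weak limit of $\omega_t$ has minimal singularities and solves (1.1). By Theorem 1.1, this limit is $T_{\alpha,\mu}$.

Suppose now that $\alpha^2=0$; we may assume $\alpha\ne0$ and $n\ge2$. Then $m\le1$.

If $m=0$, equation (1.1) does not involve $T$, so by uniqueness $\mathcal M=V+\mathbb R$. Applying this to $\max\{\psi,V-j\}$ for any $\theta$-psh $\psi$, we see that $\alpha$ contains only one positive current. Then (i) is clear.

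If $m=1$, let $S$ be the non-pluripolar part of $\theta_V$, and put $Q(\xi,\xi')=\xi\cdot\xi'\cdot\{\omega_X\}^{n-2}$. Then $0\le Q(\alpha,\{S\})\le Q(\alpha,\alpha)=0$. Since $S$ does not charge divisors, Demailly's regularization [De] gives $Q(\{S\},\{S\})\ge0$. By the Hodge index theorem, $\{S\}=a\alpha$ with $a>0$. The current $S/a\in\alpha$ does not charge pluripolar sets, so $\alpha$ has full mass by (F1). ∎

*Proof of Corollary 1.5.* A class containing a positive current with bounded potentials is nef [De] and has full mass. All Ricci-flat Kähler metrics on $X$ have the same normalized volume form. Thus Theorem 1.4 applies with $\Lambda=0$. ∎

**Example 3.8.** Let $E$ be a flat unitary bundle of rank $m+1$ over a compact Kähler manifold. Let $G\subset PU(m+1)$ be the closure of its projective holonomy. On $X=\mathbb P(E)$, the Fubini–Study forms of the fibres define a closed semi-positive form $\theta$ of rank $m$. Put $\alpha=\{\theta\}$.

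By (2.1), each $u\in\mathcal W_\alpha$ satisfies $du\wedge d^cu\wedge\theta^m=0$. So $u$ is constant along the flat leaves, and it comes from a $G$-invariant function on $\mathbb P^m$.

Let $\mu$ be a smooth volume form of mass one on $X$. Let $\bar\mu$ be the $G$-invariant volume form on $\mathbb P^m$ which has the same image in $\mathbb P^m/G$. Then $T_{\alpha,\mu}$ is induced by Yau's solution $\omega$ for $\bar\mu$, and
$$Z_{\alpha,\mu}=(\mathbb P^m,\omega)/G .$$
If $G$ is a maximal torus, (1.1) is a real Monge–Ampère equation and $Z_{\alpha,\mu}$ is a simplex of real dimension $m$. If $G=PU(m+1)$, it is a point. Thus $Z_{\alpha,\mu}$ need not be a complex space, and (1.1) cannot in general be imposed for all continuous test functions.

## References

[BT] E. Bedford and B. A. Taylor, *Fine topology, Šilov boundary, and $(dd^c)^n$*, J. Funct. Anal. 72 (1987).

[BBGZ] R. Berman, S. Boucksom, V. Guedj and A. Zeriahi, *A variational approach to complex Monge–Ampère equations*, Publ. Math. IHÉS 117 (2013).

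[Bl] Z. Błocki, *Uniqueness and stability for the complex Monge–Ampère equation on compact Kähler manifolds*, Indiana Univ. Math. J. 52 (2003).

[BEGZ] S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi, *Monge–Ampère equations in big cohomology classes*, Acta Math. 205 (2010).

[DDL1] T. Darvas, E. Di Nezza and C. H. Lu, *Monotonicity of nonpluripolar products and complex Monge–Ampère equations with prescribed singularity*, Anal. PDE 11 (2018).

[DDL2] T. Darvas, E. Di Nezza and C. H. Lu, *Log-concavity of volume and complex Monge–Ampère equations with prescribed singularity*, Math. Ann. 379 (2021).

[De] J.-P. Demailly, *Regularization of closed positive currents and intersection theory*, J. Algebraic Geom. 1 (1992).

[DMV] T.-C. Dinh, G. Marinescu and D.-V. Vu, *Moser–Trudinger inequalities and complex Monge–Ampère equation*, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 24 (2023).

[DS] T.-C. Dinh and N. Sibony, *Decay of correlations and the central limit theorem for meromorphic maps*, Comm. Pure Appl. Math. 59 (2006).

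[EK] A. El Kacimi-Alaoui, *Opérateurs transversalement elliptiques sur un feuilletage riemannien et applications*, Compositio Math. 73 (1990).

[FT] S. Filip and V. Tosatti, *Canonical currents and heights for K3 surfaces*, Camb. J. Math. 11 (2023).

[FO] X. Fu and Z. Ouyang, *Rigid and nonrigid isotropic nef classes on K3 surfaces*, arXiv:2609.33632.

[GT] V. Guedj and T. D. Tô, *Kähler families of Green's functions*, arXiv:2405.17232.

[GZ] V. Guedj and A. Zeriahi, *Degenerate complex Monge–Ampère equations*, EMS Tracts in Mathematics 26, 2017.

[GPSS1] B. Guo, D. H. Phong, J. Song and J. Sturm, *Diameter estimates in Kähler geometry*, Comm. Pure Appl. Math. 77 (2024).

[GPSS2] B. Guo, D. H. Phong, J. Song and J. Sturm, *Diameter estimates in Kähler geometry II: removing the small degeneracy assumption*, arXiv:2405.18280.

[GPT] B. Guo, D. H. Phong and F. Tong, *On $L^\infty$ estimates for complex Monge–Ampère equations*, Ann. of Math. 198 (2023).

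[GSS] B. Guo, J. Song and J. Sturm, *Geometric stability for complex Monge–Ampère equations*, arXiv:2609.28978.

[HSU] H. Hess, R. Schrader and D. A. Uhlenbrock, *Kato's inequality and the spectral distribution of Laplacians on compact Riemannian manifolds*, J. Differential Geom. 15 (1980).

[Ko] S. Kołodziej, *The complex Monge–Ampère equation*, Acta Math. 180 (1998).

[LX] B. Lehmann and J. Xiao, *Correspondences between convex geometry and complex geometry*, Épijournal Géom. Algébrique 1 (2017).

[LY] P. Li and S.-T. Yau, *On the parabolic kernel of the Schrödinger operator*, Acta Math. 156 (1986).

[Lu] C. H. Lu, *Comparison of Monge–Ampère capacities*, Ann. Polon. Math. 126 (2021).

[NV] D.-B. Nguyen and D.-V. Vu, *Uniform diameter estimates for Kähler metrics in big cohomology classes*, arXiv preprint, 2024.

[Po] D. Popovici, *Sufficient bigness criterion for differences of two nef classes*, Math. Ann. 364 (2016).

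[Ri] M. A. Rieffel, *Metrics on states from actions of compact groups*, Doc. Math. 3 (1998).

[SSV] N. Sibony, A. Soldatenkov and M. Verbitsky, *Rigid currents on compact hyperkähler manifolds*, arXiv:2303.11362.

[ST] J. Song and G. Tian, *Canonical measures and Kähler–Ricci flow*, J. Amer. Math. Soc. 25 (2012).

[Sz] G. Székelyhidi, *Gromov–Hausdorff limits of collapsing Calabi–Yau fibrations*, arXiv preprint, 2025.

[To1] V. Tosatti, *Adiabatic limits of Ricci-flat Kähler metrics*, J. Differential Geom. 84 (2010).

[To2] V. Tosatti, *Ricci-flat metrics on Calabi–Yau manifolds*, arXiv:2509.25607.

[VV] G. Vigny and D.-V. Vu, *Lebesgue points of functions in the complex Sobolev space*, Internat. J. Math., doi:10.1142/S0129167X24500149.

[Vu] D.-V. Vu, *Uniform diameter estimates for Kähler metrics*, arXiv preprint, May 2024.

[WN] D. Witt Nyström, *Monotonicity of non-pluripolar Monge–Ampère masses*, Indiana Univ. Math. J. 68 (2019).

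[X] M. Xia, *Integration by parts formula for non-pluripolar products*, arXiv preprint, 2019.

[Y] S.-T. Yau, *On the Ricci curvature of a compact Kähler manifold and the complex Monge–Ampère equation. I*, Comm. Pure Appl. Math. 31 (1978).

[ZZ] W. Zhang and Y. Zhang, *Optimal geometric estimates for compact Kähler manifolds of a Nash entropy bound*, arXiv:2606.12063.
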